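# Optimal space for estimating and tracking ℓ_p norms in insertion-only streams, 0 < p < 2

Claude

*Autonomous unpublished manuscript*

## Abstract

For every fixed $p\in(0,2)$, we show that the $\ell_p$ norm of an insertion-only stream of length $m$ over $[n]$ can be $(1\pm\varepsilon)$-approximated at all times, with probability $1-\delta$, in
$$O\big(\varepsilon^{-2}(\log\log m+\log(1/\delta))+\log(nm)\big)\ \text{bits}.$$
For weak tracking, or for a single query, the $\log\log m$ term disappears. No random oracle is used. We prove matching lower bounds for $p\ne1$ in the usual range of parameters.

For $1<p<2$, the best previous bound was $O(\varepsilon^{-2}\log n)$ bits even for a single query with constant $\delta$ and $m=\mathrm{poly}(n)$. We show that the answer is $\Theta(\varepsilon^{-2}+\log n)$. The main tool is a randomized counter that follows one coordinate of a $p$-stable sketch to constant accuracy using a constant expected number of bits.

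## 1. Introduction

A stream $i_1,\dots,i_m\in[n]$ defines frequency vectors $x^{(t)}$, where $x^{(t)}_i=\#\{s\le t:i_s=i\}$. An algorithm outputs $N_t$ after update $t$. We consider three guarantees, each required to hold with probability $1-\delta$ on every fixed stream.

- **Estimation:** $|N_m-\|x^{(m)}\|_p|\le\varepsilon\|x^{(m)}\|_p$.
- **Weak tracking:** $|N_t-\|x^{(t)}\|_p|\le\varepsilon\|x^{(m)}\|_p$ for all $t$.
- **Strong tracking:** $|N_t-\|x^{(t)}\|_p|\le\varepsilon\|x^{(t)}\|_p$ for all $t$.

The algorithm knows $n$ and the length bound $m$, and it may toss coins. Space is measured in bits, and includes all stored randomness and working memory.

### Previous results

**Tracking.** For $0<p\le2$, Błasiok, Ding and Nelson [BDN17] obtained weak and strong tracking in, respectively,
$$O\Big(\frac{\log(nm)}{\varepsilon^2}\log\frac1{\varepsilon\delta}\Big)\quad\text{and}\quad O\Big(\frac{\log(nm)}{\varepsilon^2}\Big(\log\frac1{\varepsilon\delta}+\log\log m\Big)\Big)$$
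bits. To our knowledge these are the best published tracking bounds for non-integer $p$. For $p=2$ the $\log(1/\varepsilon)$ term is unnecessary [BCI+17]. Błasiok [Bła18] obtained optimal tracking bounds for distinct elements.

**Estimation.** Take $m=\mathrm{poly}(n)$ and $\delta$ constant. Stable sketches use $O(\varepsilon^{-2}\log n)$ bits [Ind06, KNW10a]. The known lower bound for $p\in(0,2)\setminus\{1\}$ is $\Omega(\varepsilon^{-2}+\log n)$ [AMS99, Woo04].

For $p<1$, Jayaram and Woodruff [JW19] achieved
$$O\Big(\varepsilon^{-2}\big(\log\log n+\log\tfrac1\varepsilon\big)+\tfrac{\log(1/\varepsilon)}{\log\log(1/\varepsilon)}\log n\Big)$$
bits. Also for $p<1$, Cohen [Coh17] reduced the problem to a form of distinct counting.

For $1<p<2$, a bound of $\tilde O(\varepsilon^{-2}+\log n)$ was known only for randomly ordered streams [BVWY18]. The gap for worst-case streams is left open in [JW19] and [BZ25].

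**The case $p=2$.** Braverman and Zamir [BZ25] proved a lower bound of $\Omega(\varepsilon^{-2}\log(\varepsilon^2n))$. Swartworth, Woodruff and Zhou [SWZ26] extended it to small $\delta$. The conference version of [BZ25] claimed an extension to $1<p<2$, which the authors retracted in the second arXiv version. Theorem 1 shows that no such extension is possible.

### New results

**Theorem 1.** Fix $p\in(0,2)$. For all $n,m\ge4$ and $\varepsilon,\delta\in(0,1/3]$, there are one-pass algorithms with the following worst-case space bounds.

(a) Weak tracking, and hence estimation: $O(\varepsilon^{-2}\log(1/\delta)+\log(nm))$ bits.

(b) Strong tracking: $O(\varepsilon^{-2}(\log\log m+\log(1/\delta))+\log(nm))$ bits.

**Theorem 2.** Fix $p\in(0,2)\setminus\{1\}$. There is $\varepsilon_0(p)>0$ such that the following holds whenever $\varepsilon\le\varepsilon_0(p)$, $\delta\le1/3$, $m\ge n$ and $\varepsilon^{-2}\log(1/\delta)\le n^{0.9}$.

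(a) Estimation needs $\Omega(\varepsilon^{-2}\log(1/\delta)+\log n)$ bits.

(b) Strong tracking needs $\Omega(\varepsilon^{-2}(\log\log n+\log(1/\delta))+\log n)$ bits.

Compared with [BDN17], the factor $\log(nm)$ becomes an additive term and the $\log(1/\varepsilon)$ disappears. In the range of Theorem 2 with $m=\mathrm{poly}(n)$, the space complexity of all three problems is determined up to constant factors.

Both exclusions are necessary. The case $p=1$ is just counting, and Theorem 1 is false at $p=2$ by [BZ25]. Our constants depend on $p$ and are very large.

### Ideas

We start from Indyk's sketch coordinate $S_t=\langle Z,x^{(t)}\rangle/A$, where $Z$ has $p$-stable entries and $A$ is roughly the norm. As in [KNW10a], we estimate $\mathbb E\cos S_t=\exp(-\|x^{(t)}\|_p^p/A^p)$.

Because $p<2$ and the stream has no deletions, the small increments of $S$ have a small sum of squares, however time is partitioned (Section 2). We can therefore group small updates into blocks, sum only a random few of the blocks, and rescale. An ignored block costs no memory.

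Repeating this operation gives a counter whose expected size does not depend on $n$ or $m$ (Section 3). A single counter occasionally needs many bits, but many counters rarely do so at once. This counter is the main new ingredient.

The remaining steps adapt known ideas.

- We generate $Z$ by recycling seeds, in the spirit of [NZ96] (Section 4).
- Multilevel Monte Carlo [Gil08] removes the bias of the counters at a constant-factor cost, and chaining makes the error bound uniform in time (Section 5).
- A constant-factor tracker supplies $A$, and expander walks amplify the success probability (Section 6). This architecture, including the use of variable-length counters, follows work on distinct elements [KNW10b, Bła18].

**Conventions.** Logarithms are base 2. The constants $C,c>0$ and those hidden in $O(\cdot)$ depend only on $p$, and may change from line to line. We write $\preceq$ for coordinatewise order, and put
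$$\alpha=\frac{2-p}{24},\qquad\beta=\frac{\alpha}{100},\qquad\gamma=\frac{p\beta}{2}.$$

## 2. Stable sketches have regular paths

A *path* is a real sequence $X=(X_0,\dots,X_m)$ with $X_0=0$. A *jump* is a time $t$ with $X_t\ne X_{t-1}$. Let $\mathrm{TV}(X)=\sum_t|X_t-X_{t-1}|$. For $0<h\le\infty$ let
$$V_h(X)=\max_{t_0<\dots<t_k}\Big(\sum_{i=1}^k\min\{|X_{t_i}-X_{t_{i-1}}|,h\}^2\Big)^{1/2},\qquad V=V_\infty.$$
By Minkowski's inequality, $V_h(X+Y)\le V_h(X)+V_h(Y)$. We also have
$$V_h\le V,\qquad\|X\|_\infty\le V(X)\le\mathrm{TV}(X),\qquad V_h(X)^2\le h\,\mathrm{TV}(X).$$

Call $X$ **$\Lambda$-regular** if $V(X)\le\Lambda$ and $V_h(X)\le\Lambda h^\alpha$ for all $h\le1$.

The first lemma is a version of the Rademacher–Menshov inequality.

**Lemma 3.** Let $\sigma_1,\dots,\sigma_K$ be random variables with $\mathbb E\sigma_i\sigma_j=\mathbf 1[i=j]$. Let $0=w^{(0)}\preceq\dots\preceq w^{(m)}$ be fixed vectors in $\mathbb R^K$, and put $X_t=\langle\sigma,w^{(t)}\rangle$. Then
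$$\mathbb E\,V(X)^2\le C\log^2(2K)\,\|w^{(m)}\|_2^2.$$

*Proof.* Assume $\|w^{(m)}\|_2=1$. Interpolate linearly between the vectors, and parametrize the resulting curve as $w(u)$ with $u=\|w(u)\|_2^2\in[0,1]$. For $I=[u,u']$ put $\Delta_I=\langle\sigma,w(u')-w(u)\rangle$. Monotonicity gives $\|w(u')-w(u)\|_2^2\le u'-u$, so $\mathbb E\Delta_I^2\le|I|$.

Let $L=2\lceil\log(2K)\rceil$. Every interval splits into at most two dyadic intervals of each length $2^{-\ell}$, $0\le\ell\le L$, and at most two remainders of length at most $2^{-L}$.

Take any family of non-overlapping intervals. Each of their remainders $I'$ has $|\Delta_{I'}|\le2^{-L/2}\|\sigma\|_2$. The sum of $|\Delta_{I'}|$ over all remainders is at most $\sum_i|\sigma_i|w_i(1)\le\|\sigma\|_2$. Cauchy–Schwarz therefore gives
$$V(X)^2\le(2L+4)\Big(\sum_{I\text{ dyadic},\ |I|\ge2^{-L}}\Delta_I^2+2^{-L/2}\|\sigma\|_2^2\Big).$$
The right side has expectation at most $(2L+4)(L+2)$. ∎

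Call a random vector $Z\in\mathbb R^n$ **admissible** if $Z_i=\sigma_iW_i$, where

- $W_i\ge0$ and $\Pr(W_i>w)\le Cw^{-p}$ for all $w>0$;
- $\sigma_i\in\{\pm1\}$ and $\mathbb E[\sigma_i\sigma_j\mid W]=0$ for $i\ne j$.

**Lemma 4.** Let $Z$ be admissible, and let $0=y^{(0)}\preceq\dots\preceq y^{(m)}$ satisfy $\|y^{(m)}\|_p\le1$. For every $\Lambda\ge1$, the path $S_t=\langle Z,y^{(t)}\rangle$ is $\Lambda$-regular with probability at least $1-C\Lambda^{-p/4}$.

*Proof.* Put $a_i=W_iy_i^{(m)}$. The tail bound gives $\mathbb E\,\#\{i:a_i>w\}\le Cw^{-p}$. Let
$$I_*=\{i:a_i>1\},\qquad I_\ell=\{i:2^{-\ell-1}<a_i\le2^{-\ell}\}\quad(\ell\ge0),$$
and split $S=S^*+\sum_\ell S^\ell$ accordingly.

Let $\lambda\ge1$. Since $1+p/2>p$, Markov's inequality and a union bound show that, except with probability $C\lambda^{-1}+C\lambda^{-p}$,
$$\max_ia_i\le\lambda,\qquad|I_*|\le\lambda,\qquad|I_\ell|\le\lambda2^{(1+p/2)\ell}\ \text{ for all }\ell.$$

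Condition on such a $W$. By monotonicity, $\mathrm{TV}(S^*)\le\lambda^2$ and $\mathrm{TV}(S^\ell)\le\lambda2^\ell$. Also $\sum_{i\in I_\ell}a_i^2\le\lambda2^{-12\alpha\ell}$, so Lemma 3 gives
$$\mathbb E[V(S^\ell)\mid W]\le C\log(2\lambda4^\ell)\sqrt\lambda\,2^{-6\alpha\ell}\le C\lambda2^{-4\alpha\ell}.$$
Hence, except with further probability $C/\lambda$, we have $V(S^\ell)\le\lambda^22^{-2\alpha\ell}$ for all $\ell$.

In that case $V(S)\le C\lambda^2$. For $h\le1$, take $L=\lceil\frac12\log(1/h)\rceil$. Then
$$V_h(S)\le\Big(h\,\mathrm{TV}\big(S^*+\textstyle\sum_{\ell<L}S^\ell\big)\Big)^{1/2}+\displaystyle\sum_{\ell\ge L}V(S^\ell)\le C\lambda h^{1/4}+C\lambda^2h^\alpha\le C\lambda^2h^\alpha.$$
So $S$ is $C\lambda^2$-regular except with probability $C\lambda^{-p/2}$. Taking $\lambda=c\sqrt\Lambda$ proves the lemma, which is trivial for bounded $\Lambda$. ∎

## 3. A small counter for regular paths

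Let $b_0$ be a sufficiently large integer depending on $p$, and define
$$b_{j+1}=\lfloor7b_j/6\rfloor,\qquad H_j=2^{b_j},\qquad q_j=2^{-\lceil\beta b_j\rceil}.$$
Then $H_j^{8/7}\le H_{j+1}\le H_j^{7/6}$ and $\frac12H_j^{-\beta}\le q_j\le H_j^{-\beta}$.

### One stage

**Stage $j$** reads the increments of a path $X$ and emits the increments of a path $X'$. Write $H=H_j$ and $q=q_j$.

The stage divides time into *blocks*. At the start of each block, including the first, it tosses a fresh *wake coin*. With probability $q$ it is *awake* for the block and holds a register $\mathsf r$, initially $0$. Otherwise it is *asleep* and stores nothing.

On a zero increment the stage emits $0$. On an increment $u\ne0$ it does the following.

1. Round $u$ toward zero to a multiple $\tilde u$ of $H^{-15}$.
2. Toss a *cut coin* with heads probability $H^{-3}$. The current time is a *cut* if the coin is heads or $|u|>H^{-5}$.
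3. If the time is not a cut, emit $0$. If awake, add $\tilde u$ to $\mathsf r$ and clip the result to $[-1,1]$.
4. If the time is a cut, emit $\tilde u+\mathsf r/q$, with $\mathsf r=0$ if asleep. Then start a new block.

A sleeping stage still performs these steps, since they require no stored state. The cuts are independent of the wake coins.

**Lemma 5.** Let $X$ be a fixed path with at most $H^{14}$ jumps and $V(X)\le H^{1/2}$. With probability at least $1-2q$, the output $X'$ has at most $H^{12}$ jumps and
$$V(X'-X)\le q^{-2}\big(V_{1/H}(X)+1/H\big).$$

*Proof.* At most $V(X)^2H^{10}\le H^{11}$ jumps exceed $H^{-5}$ in size. So the expected number of cuts is at most $2H^{11}$, and there are more than $H^{12}$ cuts with probability at most $2/H$. The probability that some $H^4$ consecutive jumps include no cut is at most $H^{14}e^{-H}$. These two probabilities sum to at most $q$.

Fix cut coins for which neither event occurs. The output jumps only at cuts, so it has at most $H^{12}$ jumps. In each block, the non-cut increments have total absolute value at most $H^4H^{-5}=1/H$. In particular, clipping never occurs.

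Put $v=V_{1/H}(X)$. Let $c(t)$ be the last cut at or before $t$, or $0$ if there is none. For a block $B$ that ends with a cut at time $\tau_B$, let $s_B$ be the sum of its non-cut increments, and let $\xi_B$ indicate that the stage was awake. Then $X'-X=M-P+E$, where
$$M_t=\sum_{B:\ \tau_B\le t}(\xi_B/q-1)s_B,\qquad P_t=X_t-X_{c(t)},$$
and $E$ is the effect of rounding. We bound each term.

*The term $E$.* Each jump contributes an error of at most $H^{-15}/q$. So $V(E)\le\mathrm{TV}(E)\le1/(qH)$.

*The term $M$.* The $s_B$ are increments of $X$ over disjoint intervals, and $|s_B|\le1/H$. So $\sum_Bs_B^2\le v^2$. The variables $\xi_B/q-1$ are independent and centered, with variance at most $1/q$. Normalize them, absorb the signs of the $s_B$ into them, and apply Lemma 3. This gives $\mathbb EV(M)^2\le Cb_j^2v^2/q$. By Markov's inequality, $V(M)\le Cb_jv/q$ with probability at least $1-q$.

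*The term $P$.* Take any $t_0<\dots<t_k$. If $c(t_{i-1})=c(t_i)$, then $P_{t_i}-P_{t_{i-1}}=X_{t_i}-X_{t_{i-1}}$, which has size at most $1/H$. These indices contribute at most $v^2$ to the sum of squared increments.

For the other indices use $(P_{t_i}-P_{t_{i-1}})^2\le2P_{t_i}^2+2P_{t_{i-1}}^2$. Among these indices the values $c(t_i)$ are distinct, so the intervals $(c(t_i),t_i]$ are disjoint. Since $|P_t|\le1/H$, it follows that $\sum P_{t_i}^2\le v^2$. The same argument gives $\sum P_{t_{i-1}}^2\le v^2$. Hence $V(P)^2\le5v^2$.

Altogether $V(X'-X)\le(Cb_j/q+\sqrt5)v+1/(qH)$. This implies the claim, because $1/q\ge2^{\beta b_j}$ and $b_0$ is large. ∎

### The counter

Let $J\ge j$ be the least index with $H_J\ge m$. A **level-$j$ counter** passes its input through stages $J,J-1,\dots,j$ in this order, with independent coins.

An *accumulator* sums the increments emitted by stage $j$. It clips its sum to $[-H_j,H_j]$, and it ignores everything after its first $H_j^{12}$ nonzero increments. Its value at time $t$ is the output $\widehat S_t$.

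**Proposition 6.** Level-$j$ counters have the following properties.

(a) The output always has at most $H_j^{12}$ jumps.

(b) If the input $S$ is a fixed $H_j^{\alpha/4}$-regular path, then $\|\widehat S-S\|_\infty\le H_j^{-\alpha/4}$ with probability at least $1-CH_j^{-\beta}$.

(c) Consider counters of levels $j_1,\dots,j_Q$ with arbitrary fixed inputs and independent coins. At any fixed time and for any $z>0$, with probability at least $1-2^{-z}$, their concatenated states occupy at most $C(b_{j_1}+\dots+b_{j_Q}+z)$ bits.

*Proof.* Part (a) holds by construction.

(b) Put $X^{J+1}=S$, and let $X^i$ be the output of stage $i$. We show by downward induction that
$$X^i\text{ has at most }H_i^{12}\text{ jumps},\qquad e_i:=V(X^i-S)\le H_i^{-\alpha/4},\tag{1}$$
where step $i$ fails with conditional probability at most $2q_i$.

The case $i=J+1$ is immediate. Condition on the coins of the stages above $i$, and suppose (1) holds for $i+1$. Then $X^{i+1}$ has at most $H_{i+1}^{12}\le H_i^{14}$ jumps, and $e_{i+1}\le H_i^{-2\alpha/7}$. Since $H_j\le H_i$, regularity gives
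$$V(X^{i+1})\le H_i^{\alpha/4}+1\le H_i^{1/2},\qquad V_{1/H_i}(X^{i+1})\le H_i^{-3\alpha/4}+H_i^{-2\alpha/7}.$$
So Lemma 5 applies. With probability at least $1-2q_i$, it gives the bound on jumps and
$$e_i\le e_{i+1}+3q_i^{-2}H_i^{-2\alpha/7}\le16H_i^{\alpha/50-2\alpha/7}\le H_i^{-\alpha/4}.$$
The last step uses $2/7-1/50>1/4$ and that $b_0$ is large.

The total failure probability is at most $\sum_{i\ge j}2q_i\le CH_j^{-\beta}$. When (1) holds for $i=j$, the accumulator never clips or ignores a nonzero increment, so $\widehat S=X^j$.

(c) The accumulator holds a multiple of $H_j^{-15}$ in $[-H_j,H_j]$ and a count up to $H_j^{12}$. This takes $O(b_j)$ bits. After it we list the awake stages, each with its index $i$ and its register in $O(b_i)$ bits, and then an end marker. This self-delimiting encoding has length $O(b_j+U)$, where $U=\sum_ib_i\mathbf 1[\text{stage }i\text{ is awake}]$.

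Given the coins of all higher stages and its own cut coins, stage $i$ is awake at the given time with probability $q_i$. So the indicators are independent, and for large $b_0$,
$$\mathbb E\,2^{\beta U/2}\le\prod_i(1+q_iH_i^{\beta/2})\le\prod_{i\ge0}(1+H_i^{-\beta/2})\le2.$$
For $Q$ independent counters, Markov's inequality gives
$$\Pr\big(U_1+\dots+U_Q>(2/\beta)(Q+z)\big)\le2^{-z}.$$
Finally, $Q\le b_{j_1}+\dots+b_{j_Q}$. ∎

## 4. Generating a row from a short seed

Let $\mathcal Z$ be the symmetric $p$-stable variable with $\mathbb E\cos(y\mathcal Z)=e^{-|y|^p}$. It satisfies $\Pr(|\mathcal Z|>w)\le Cw^{-p}$.

We use a standard discretization. By [CMS76], $|\mathcal Z|$ is distributed as
$$\frac{\sin p\theta}{(\cos\theta)^{1/p}}\Big(\frac{\cos((1-p)\theta)}{\ln(1/u)}\Big)^{(1-p)/p},$$
with $(\theta,u)$ uniform on $(0,\pi/2)\times(0,1)$. Outside a boundary strip of probability at most $\zeta$, this function and its gradient are bounded by $\zeta^{-O(1)}$. So $O(\log(1/\zeta))$ leading bits of $(2\theta/\pi,u)$ determine a nonnegative lower approximation $W$ with error at most $\zeta$. On the strip we set $W=0$.

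The variable $W$ is a dyadic rational with $O(\log(1/\zeta))$ bits, computable in that much space. It satisfies
$$\Pr(W>w)\le Cw^{-p},\qquad\big|\mathbb E\cos(yW)-e^{-|y|^p}\big|\le3\zeta\quad(|y|\le1).\tag{2}$$
Integrating the tail bound and using $p<2$ gives
$$\mathbb E\min(y^2W^2,1)\le C|y|^p.\tag{3}$$

**Lemma 7.** Let $\sigma_i$ be 4-wise independent uniform signs, let $a_i$ be reals, and put $z_i=\min(a_i^2,1)$. Then
$$\Big|\mathbb E\cos\Big(\sum_i\sigma_ia_i\Big)-1+\sum_i(1-\cos a_i)\Big|\le C\sum_{i\ne j}z_iz_j.$$

*Proof.* Let $|a_1|$ be largest, and put $\rho=\sum_{i\ge2}z_i$. Then
$$\sum_{i\ne j}z_iz_j=2z_1\rho+\rho^2-\sum_{i\ge2}z_i^2\ge\rho(z_1+\rho).$$
If $\rho\ge1$, the left side of the claim is at most $2+2(z_1+\rho)\le4\rho(z_1+\rho)$.

If $\rho<1$, put $\Sigma=\sum_{i\ge2}\sigma_ia_i$. Then $\mathbb E\Sigma^2=\rho$, $\mathbb E\Sigma^4\le3\rho^2$ and $\mathbb E\sigma_1\Sigma=\mathbb E\sigma_1\Sigma^3=0$. In the identity
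$$\cos(\sigma_1a_1+\Sigma)=\cos a_1\cos\Sigma-\sigma_1\sin a_1\sin\Sigma,$$
expand to third order in $\Sigma$. The expectation is $(1-\rho/2)\cos a_1+O(\rho^2)$. On the other hand,
$$1-\sum_i(1-\cos a_i)=\cos a_1-\rho/2+O(\rho^2).$$
The difference is $(1-\cos a_1)\rho/2+O(\rho^2)=O(\rho(z_1+\rho))$. ∎

From now on, $\eta\le1/2$ is a power of two.

**Lemma 8.** There is an admissible $Z\in\mathbb R^n$, determined by a uniform seed of $O(\log n+\eta^{-1}\log(1/\eta))$ bits, such that
$$\big|\mathbb E\cos\langle Z,y\rangle-e^{-\|y\|_p^p}\big|\le C\eta\qquad\text{whenever }\|y\|_p\le1.$$
Each $Z_i$ has $O(\log(n/\eta))$ bits and is computable in space linear in the seed length.

*Proof.* Take $\zeta=\eta/n$, $B=1/\eta$ and $Q=B^4$. By polynomial hashing, a string $s$ of $O(\log(n/\eta))$ bits specifies pairwise independent copies $W_1(s),\dots,W_n(s)$ of $W$. Another such string $s'$ specifies 4-wise independent uniform signs $\sigma_i(s')$.

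Choose the following objects independently of one another:

- a pairwise independent hash function $h:[n]\to[B]$;
- a table of pairwise independent uniform strings $s_1,\dots,s_Q$;
- a table of pairwise independent uniform strings $s'_1,\dots,s'_Q$;
- independent uniform indices $r_1,\dots,r_B\in[Q]$ and signs $\chi_1,\dots,\chi_B$.

The first three objects are stored implicitly in $O(\log(n/\eta))$ bits. The last takes $O(B\log B)$ bits. Define
$$Z_i=\chi_b\,\sigma_i(s'_{r_b})\,W_i(s_{r_b}),\qquad\text{where }b=h(i).$$

Each magnitude is distributed as $W$. The magnitudes are determined by $h$, the indices and the first table. Given these, the signs are pairwise uncorrelated. So $Z$ is admissible.

Given $h$ and both tables, the contributions of the buckets $h^{-1}(b)$ to $\langle Z,y\rangle$ are independent and symmetric. So the conditional mean of $\cos\langle Z,y\rangle$ is $\prod_b\widehat\phi_b$, where
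$$\widehat\phi_b=\frac1Q\sum_{r=1}^Q\cos\Big(\sum_{i:\,h(i)=b}\sigma_i(s'_r)W_i(s_r)y_i\Big).$$
Let $\phi_b=\mathbb E[\widehat\phi_b\mid h]$. Pairwise independence of the table entries gives $\mathbb E|\widehat\phi_b-\phi_b|\le Q^{-1/2}$.

Put $\mu_i=|y_i|^p$, and let $\Gamma_b$ be the sum of $\mu_i\mu_j$ over distinct $i,j\in h^{-1}(b)$. Apply Lemma 7 given the magnitudes. Then average, using their pairwise independence together with (2) and (3). This gives
$$\phi_b=1-\sum_{i:\,h(i)=b}(1-e^{-\mu_i})+O\big(\Gamma_b+\zeta|h^{-1}(b)|\big).$$
By Bonferroni's inequalities, the main term differs from $\prod_{i:\,h(i)=b}e^{-\mu_i}$ by at most $\Gamma_b$.

For numbers in $[-1,1]$, the difference of two products is at most the sum of the absolute differences of their factors. Also $\mathbb E\sum_b\Gamma_b\le1/B$. So the total error is at most $BQ^{-1/2}+O(1/B+n\zeta)=O(\eta)$. ∎

## 5. Tracking at a known scale

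We first prove a maximal inequality by chaining.

**Lemma 9.** Let $k\ge8$ be even. Let $Y:\{0,\dots,m\}\to[-2,2]$ be a random function with at most $N$ jumps, where $N\ge1$. Suppose $\mathbb EY(t)^2\le v$ for all $t$, where $v>0$. If $Y_1,\dots,Y_d$ are $k$-wise independent copies of $Y$, then
$$\mathbb E\max_t\Big|\frac1d\sum_rY_r(t)-\mathbb EY(t)\Big|\le C_kN^{1/k}\big(v^{1/4}d^{-1/2}+d^{-3/4}\big).$$

*Proof.* We may assume $v\le4$. For a function $F$ of $Y$, write $\overline F=\frac1d\sum_rF(Y_r)-\mathbb EF$.

Suppose $|F|\le4$ and $\mathbb EF^2\le32w$, where $0<w\le4$. Expand $\mathbb E(d\overline F)^k$ in the centered summands. Terms in which some index occurs exactly once vanish. The terms with $s\le k/2$ distinct indices contribute at most $C_k(dw)^s$. Hence
$$\mathbb E\overline F^{\,k}\le C_k\big((w/d)^{k/2}+wd^{1-k}\big).$$
For any family of at most $5N/w$ such functions, summing the $k$th moments gives
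$$\mathbb E\max_F|\overline F|\le C_kN^{1/k}\big(w^{1/4}d^{-1/2}+d^{-7/8}\big).\tag{4}$$

Let $\mu(t)\le N$ be the expected number of jumps up to time $t$, and put $w_\ell=v2^{-\ell}$. Call the level sets of $\lfloor\mu(t)/w_\ell\rfloor$ the *$\ell$-cells*. They are intervals, and they refine the $(\ell-1)$-cells. There are at most $5N/w_\ell$ of them. On any given $\ell$-cell, $Y$ is non-constant with probability at most $w_\ell$.

Let $\pi_\ell t$ be the first point of the $\ell$-cell containing $t$, and let $L=\lceil\log d\rceil$. Write
$$Y(t)=Y(\pi_0t)+\sum_{\ell=1}^L\big(Y(\pi_\ell t)-Y(\pi_{\ell-1}t)\big)+\big(Y(t)-Y(\pi_Lt)\big).$$
As $t$ varies, (4) applies to the first term with $w=w_0$, and to the $\ell$th summand with $w=w_\ell$.

The last term is bounded in absolute value by $G=4\cdot\mathbf 1[Y\text{ is non-constant on the }L\text{-cell of }t]$. Its centered average is therefore at most $|\overline G|+2\mathbb EG\le|\overline G|+32/d$ in absolute value. Inequality (4) applies to the functions $G$ with $w=w_L$.

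Sum these $L+2$ bounds. The terms $w_\ell^{1/4}$ decrease geometrically, and $(L+2)d^{-7/8}=O(d^{-3/4})$. ∎

### The estimator

Let $L$ be the least index with $H_L^{-\gamma}\le\eta$. Put $d_j=\lceil\eta^{-2}2^{-j}\rceil$ for $0\le j\le L$. By minimality, $H_L^\gamma\le C\eta^{-2}$, and so $b_L=O(\log(1/\eta))$. Since $b_j\le b_0(7/6)^j$,
$$\sum_{j\le L}d_jb_j^2\le b_0^2\eta^{-2}\sum_{j\ge0}(49/72)^j+\sum_{j\le L}b_j^2=O(\eta^{-2}).\tag{5}$$

Fix an even constant $k\ge192/\gamma$. Generate rows $Z^1,\dots,Z^{d_0}$ by Lemma 8 from $k$-wise independent seeds. The *master seed* specifying all of them has $O(\log n+\eta^{-2})$ bits.

The estimator is given a scale $A$, which is a power of two, and start times $s_0,\dots,s_L$. A level-$j$ counter *for row $Z$* receives the increment $Z_{i_t}/A$ at each time $t>s_j$. Up to time $s_j$ its input and output are $0$, and it need not be stored.

For $r\le d_0$, keep a level-$0$ counter for $Z^r$, and let $Y^0_r(t)$ be the cosine of its output. For $1\le j\le L$ and $r\le d_j$, keep two further counters for $Z^r$, of levels $j$ and $j-1$. Call their outputs $\widehat S^{\,j}$ and $\widehat S^{\,j-1}$, and put
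$$Y^j_r(t)=\cos\widehat S^{\,j}_t-\cos\widehat S^{\,j-1}_t.$$
All counters have independent coins. There are at most $2d_j$ counters of level $j$. The estimate is
$$\Phi_t=\sum_{j=0}^L\frac1{d_j}\sum_{r=1}^{d_j}Y^j_r(t).$$
It can be evaluated to additive error $\eta$ with $O(\log(1/\eta))$-bit arithmetic. This error is absorbed in the next bound.

**Proposition 10.** Suppose $T$ and $s_0,\dots,s_L\le T$ are fixed times with $\|x^{(T)}\|_p\le A$ and $\|x^{(s_j)}\|_p\le A/H_j$ for all $j$. Then
$$\mathbb E\max_{t\le T}\big|\Phi_t-\exp(-\|x^{(t)}\|_p^p/A^p)\big|\le C\eta.$$

*Proof.* Consider one row $Z$, and restrict all paths to $t\le T$. Put
$$S_t=\langle Z,x^{(t)}\rangle/A,\qquad S'_t=S_{\min(t,s_j)}.$$
The input to a level-$j$ counter is $S-S'$.

Lemma 4 applies to both $S-S'$ and $H_jS'$. So both are $H_j^{\alpha/4}$-regular, except with probability $CH_j^{-p\alpha/16}$. By Proposition 6(b), except with further probability $CH_j^{-\beta}$,
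$$\|\widehat S^{\,j}-S\|_\infty\le H_j^{-\alpha/4}+H_j^{\alpha/4-1}.$$
Cosine is bounded and 1-Lipschitz, and $\gamma\le\min(\beta,p\alpha/16,\alpha/4)$. Therefore
$$\mathbb E\big|\cos\widehat S^{\,j}_t-\cos S_t\big|\le CH_j^{-\gamma}\qquad(t\le T).\tag{6}$$

*Bias.* The expectations telescope, so $\mathbb E\Phi_t=\mathbb E\cos\widehat S^{\,L}_t$. By (6) and Lemma 8, this is within $C\eta$ of $\exp(-\|x^{(t)}\|_p^p/A^p)$ for every $t\le T$.

*Fluctuations.* For fixed $j$, the functions $Y^j_r$ are $k$-wise independent and identically distributed. By Proposition 6(a), each has at most $2H_j^{12}$ jumps. By (6) and $H_{j-1}\ge H_j^{1/2}$,
$$\mathbb EY^j_r(t)^2\le CH_j^{-\gamma/2}.$$
This also holds for $j=0$, because $H_0$ is a constant.

By Lemma 9, the expected maximal deviation of the $j$th average from its mean is at most
$$CH_j^{12/k}\big(H_j^{-\gamma/8}2^{j/2}\eta+2^{3j/4}\eta^{3/2}\big)\le C\eta\,2^jH_j^{-\gamma/16}.$$
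Here we used $12/k\le\gamma/16$, and $\eta^{1/2}\le CH_j^{-\gamma/4}$ for $j\le L$. Since $H_j$ grows doubly exponentially, the sum over $j$ is $O(\eta)$. ∎

## 6. Proof of Theorem 1

### Amplification

**Lemma 11.** Suppose a procedure uses a uniform $\ell$-bit seed and fresh coins, and fails with probability at most $1/10$. One can run $R$ copies, with independent fresh coins and with seeds generated in $O(\ell+R)$ space, so that more than half succeed with probability at least $1-Ce^{-cR}$.

*Proof.* Take the seeds from a stationary random walk on an explicit constant-degree expander, such as the lazy version of the graph in [GG81]. Store the first vertex and the edge labels.

The expander Chernoff bound [Gil98, Hea08] states that, for every $[0,1]$-valued function $f$ on the vertices, the average of $f$ along the walk exceeds $\mathbb Ef+1/10$ with probability at most $Ce^{-cR}$. Apply it to the failure probability given the seed. Given the seeds, the copies are independent, and Hoeffding's inequality finishes the proof. ∎

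### Finding the scale

**Lemma 12.** There are a constant $\kappa$ and an algorithm using $O(\log(nm/\delta))$ bits with the following property. Before each update $t$ it announces an integer $g(t)\ge0$, nondecreasing in $t$. With probability at least $1-\delta$,
$$2^{g(t)-\kappa}\le\|x^{(t)}\|_p\le2^{g(t)}\qquad\text{for all }t\ge1.$$

*Proof.* Let $\bar p=\min(p,1)$, so that $\|\cdot\|_p^{\bar p}$ is subadditive. Choose a constant integer $a_0\ge0$ such that $2^{(a-1)\bar p}+1\le2^{a\bar p}$ for all $a\ge a_0$.

The algorithm runs in phases $a=a_0,a_0+1,\dots$. Phase $a$ uses fresh randomness and sees only the updates that arrive during it. Call their frequency vector $y$.

Using Lemma 11, the phase runs $R_0=C(\log\log m+\log(1/\delta))$ copies of the estimator. They use $A=2^a$, all start times at the beginning of the phase, and a small constant $\eta$. The phase ends after the first update at which the median estimate is at most $\exp(-3^{-p})$. Its memory is then released.

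Condition on the start time of a phase. Let $T$ be the first time at which $\|y\|_p$ would exceed $A/2$, or the end of the stream if there is no such time. By the choice of $a_0$, we have $\|y\|_p\le A$ at time $T$.

Apply Proposition 10, Markov's inequality and Lemma 11. With probability $1-Ce^{-cR_0}$, at all times up to $T$, the error of the median is smaller than both gaps in
$$\exp(-2^{-p})<\exp(-3^{-p})<\exp(-4^{-p}).$$
Call the phase *good* if this happens. A good phase does not end while $\|y\|_p\le A/4$, and it does not continue beyond $T$.

Since $\|x^{(m)}\|_p\le m^{1/\bar p}$, only $O(\log m)$ good phases can be completed. By a union bound, all phases are good with probability at least $1-\delta/2$. In that case, at every time $t$ in phase $a$,
$$\|x^{(t)}\|_p\le\Big(\sum_{a'\le a}2^{a'\bar p}\Big)^{1/\bar p}\le C2^a.$$
The norm is also at least $2^{a-3}$ if $a>a_0$, and at least $1$ if $a=a_0$. So we may take $g(t)$ to be $a$ plus a constant.

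A phase holds $O(\log n+R_0)$ seed bits and $O(R_0)$ counters of constant level. To bound their size, condition on its start time and seeds, and imagine its counters running to the end of the stream. Apply Proposition 6(c) with $z=\log(2m^2/\delta)$, and take a union bound over phases and times. The space is $O(\log(nm/\delta))$ throughout, except with probability $\delta/2$. The algorithm aborts if this budget would be exceeded. ∎

### The algorithm

Run Lemma 12 with failure probability $\delta/3$, independently of everything else. Condition on a successful run. Then $g$ is a fixed function, and its values are $O(\log m)$.

One *copy* of the tracker uses a single master seed. For each integer $\nu$ it runs the estimator with scale $A=2^\nu$, subject to the following rule.

> The level-$j$ counters of scale $2^\nu$ are stored, and receive update $t$, exactly when $\nu-b_j<g(t)\le\nu$.

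Thus at any time, level-$j$ counters are stored for exactly $b_j$ scales.

At time $t$, the copy takes the estimate $\Phi_t$ for $\nu=g(t)$. It clips this estimate to the interval $[e^{-1},\exp(-2^{-\kappa p})]$, which contains $\exp(-\|x^{(t)}\|_p^p/2^{\nu p})$. It then outputs
$$N_t=2^\nu(-\ln\Phi_t)^{1/p}.$$
The algorithm runs $R$ copies as in Lemma 11 and returns the median output.

**Error of one copy.** Let $\nu$ be a value of $g$. Let $T$ be the last time with $g(t)\le\nu$. Let $s_j$ be the last time with $g(t)\le\nu-b_j$, or $0$ if there is none. These are the start times produced by the rule, and
$$\|x^{(T)}\|_p\le2^\nu,\qquad\|x^{(s_j)}\|_p\le2^\nu/H_j.$$
So Proposition 10 applies. The map $\phi\mapsto(-\ln\phi)^{1/p}$ is $C$-Lipschitz on the clipping interval. Hence
$$\mathbb ED_\nu\le C\eta2^\nu,\qquad\text{where }D_\nu=\max_{t:\,g(t)=\nu}\big|N_t-\|x^{(t)}\|_p\big|.\tag{7}$$
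We choose $\eta=\Theta(\varepsilon)$ with a sufficiently small constant.

**Weak tracking.** Summing (7) over $\nu\le g(m)$ gives
$$\mathbb E\max_t\big|N_t-\|x^{(t)}\|_p\big|\le C\eta2^{g(m)}\le C\eta\|x^{(m)}\|_p.$$
So one copy fails at weak tracking with probability at most $1/10$. Take $R=C\log(1/\delta)$. With probability $1-\delta/3$, more than half of the copies succeed at all times, and then so does the median.

**Strong tracking.** By (7), $\Pr(D_\nu>\varepsilon2^{\nu-\kappa})\le1/10$ for each $\nu$. Take $R=C(\log\log m+\log(1/\delta))$. Apply Lemma 11 to each $\nu$, and take a union bound over the $O(\log m)$ values. With probability $1-\delta/3$, the median has error at most $\varepsilon2^{g(t)-\kappa}\le\varepsilon\|x^{(t)}\|_p$ at every time $t$.

**Space.** By (5), the sum of $b_j$ over all stored counters is at most
$$R\sum_{j\le L}b_j\cdot2d_j\cdot b_j=O(R\varepsilon^{-2}).$$
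Given $g$ and the seeds, the counters have fixed inputs and independent coins. Apply Proposition 6(c) with $z=\log(6m/\delta)$ just before and just after each update. With probability $1-\delta/3$, the counters always occupy $O(R\varepsilon^{-2}+\log(m/\delta))$ bits.

We store the counters consecutively in a fixed order, so they need no pointers or labels. An update scans this string and writes a new one. The other space requirements are as follows.

- An increment passing through the stages has $O(\log(nm/\varepsilon))$ bits. Indeed, $\nu$ and $b_J$ are $O(\log(m/\varepsilon))$, and stage $i$ increases its magnitude by at most $1/q_i$.
- The seeds take $O(\log n+\varepsilon^{-2}+R)$ bits.
- The $R$ values $\Phi_t$ needed for the median take $O(R\log(1/\varepsilon))$ bits.
- Lemma 12 takes $O(\log(nm/\delta))$ bits.

Since $R=\Omega(\log(1/\delta))$, the total is $O(R\varepsilon^{-2}+\log(nm))$. The algorithm aborts if this budget would be exceeded, so the bound holds in the worst case. The three failure probabilities sum to at most $\delta$. This proves Theorem 1. ∎

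## 7. Proof of Theorem 2

The ideas in this section are known. The $\log n$ term follows [AMS99], and the $\varepsilon^{-2}\log(1/\delta)$ term is a Gap-Hamming bound as in [Woo04, JW13]. Repetition over geometrically growing rounds was used for distinct elements in [Bła18]. We give a short direct proof.

Suppose the algorithm uses $s$ bits. We may assume that $n$ is large and $s\le n^{0.95}$, since otherwise there is nothing to prove. By taking the median of constantly many copies, we may also assume that $\delta$ is below a small constant.

**The stream.** Let $D=8(s+2)$. Let $K=1$ for estimation, and $K=\lfloor0.01\log n\rfloor$ for strong tracking.

In round $r=0,\dots,K-1$, draw independent uniform $u,v\in\{\pm1\}^D$. First insert $2^r$ copies of the item $(r,i,u_i)$ for each $i\in[D]$. Then insert $2^r$ copies of $(r,i,v_i)$ for each $i\in[D]$. The universe size and the stream length are both at most $n$.

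Round $r$ contributes
$$2^{rp}\big((2^{p-1}+1)D+(2^{p-1}-1)\langle u,v\rangle\big)\tag{8}$$
to $\|x\|_p^p$. At the end of round $r$, we have $\|x\|_p^p\le C2^{rp}D$.

**Error in one round.** Fix the algorithm's coins and all earlier rounds. Classify the vectors $u$ by the memory state after the first half of the round. There are at most $2^{s+1}$ classes.

Within each class, greedily pair up vectors at Hamming distance at least $D/4$. The unpaired vectors of a class lie in a Hamming ball of radius $D/4$. By Hoeffding's inequality, this ball has measure at most $e^{-D/8}$. Since $2^{s+1}e^{-D/8}\le1/2$, at least half of all vectors are paired.

For a pair $u,u'$ and any $v$, the algorithm gives the same answer at the end of the round. Since $p\ne1$, (8) shows that this answer can be correct for both only if
$$|\langle u-u',v\rangle|\le C\varepsilon D.$$
The inner product is twice a sum of $D'$ independent uniform signs, where $D/4\le D'\le D$. By the standard lower bound on binomial tails, such a sum exceeds $\theta D'$ in absolute value with probability at least $ce^{-C\theta^2D'}$, for $0\le\theta\le1/4$.

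So for $\varepsilon\le\varepsilon_0(p)$, conditionally on the past, the algorithm errs at the end of each round with probability at least $\rho=ce^{-C\varepsilon^2D}$.

**Conclusion.** It follows that $1-\delta\le(1-\rho)^K$, and hence $\rho\le2\delta/K$. Since $\delta$ is below a small constant, this gives
$$s+2=\Omega\big(\varepsilon^{-2}\log(K/\delta)\big).$$

For the $\log n$ term, use a single round with $D=\lfloor n/2\rfloor$. Take $u$ and $v$ from a code with $2^{\Omega(n)}$ words and relative distance at least $1/4$. By (8), an estimate with $\varepsilon\le\varepsilon_0(p)$ decides whether $u=v$. The private-coin communication complexity of equality on $\Omega(n)$ bits is $\Omega(\log n)$ [KN97]. So $s=\Omega(\log n)$.

Combining the two bounds proves Theorem 2. ∎
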